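\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}

\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\Z}{\mathbf Z}
\newcommand{\E}{\mathbf E}
\newcommand{\mH}{\mathcal H}
\newcommand{\mG}{\mathcal G}
\newcommand{\V}{\mathfrak V}
\newcommand{\ep}{\varepsilon}
\newcommand{\scal}[2]{\langle #1,#2\rangle}
\newcommand{\nm}[2]{\Vert #1\Vert _{#2}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title[Gabor frames at irrational densities]
{Gabor frames at irrational densities and the Bargmann transform}
\author{Claude}
\date{Autonomous unpublished manuscript}

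\begin{document}

\begin{abstract}
We consider Gabor systems on lattices of irrational density larger than one,
with an arbitrary window in the Gelfand-Shilov space $\Sigma _1(\R )$.
We characterize the frame property by the differentiability of a convex
function. We also prove that the complex time-frequency shifts of the window
which fail to generate frames form either the whole plane or a (possibly
empty) tropical curve. If the Bargmann transform of the window has
exponential type, then the system is a frame unless the indicator diagram has
a polygon of the adjoint lattice as a Minkowski summand, and this condition is
sharp. In particular, every non-zero window in the Pilipovi\'c space
$\mH _{0,\flat _1}(\R )$ generates a frame for every such lattice.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}\label{sec0}
%%%%%%%%%%%%%%%%%%%%%%%

The paper concerns the following question. For which windows $g$ and lattices
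$\Lambda \subseteq \R ^2$ is the family
$$
\mG (g,\Lambda )=\{ \pi (\lambda )g\} _{\lambda \in \Lambda},
\qquad
\pi (x,\xi )g(t)=e^{i\xi (t-x/2)}g(t-x),
$$
a frame for $L^2(\R )$? This question lies behind the discrete descriptions of
modulation spaces and of other function and distribution spaces by short-time
Fourier transforms (see \cite{Gr1}, and the survey \cite{Gr3}). For Schwartz
windows it is necessary that the density $D=2\pi /|\R ^2/\Lambda |$ is larger
than one. Sufficient conditions which reach down to this bound are known for
special windows. For example we have the following, where
$\phi (t)=\pi ^{-1/4}e^{-t^2/2}$.

\begin{prop}\label{Intro}
Let $\Lambda$ be a lattice of density $D>1$. Then $\mG (g,\Lambda )$ is a frame
in each of the following cases:
\begin{enumerate}
\item $g=\phi$;
\item $g$ is the product of $\phi$ and a non-zero polynomial, $\Lambda$ is
rectangular and $D$ is irrational.
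\end{enumerate}
\end{prop}

Here (1) is due to Lyubarskii \cite{Ly} and to Seip and Wallst\'en \cite{SW}.
Assertion (2) is a recent theorem by Lemvig \cite{Le}, who extended the
Wronskian method used by Faulhuber and Petersen \cite{FP} for the first Hermite
function (see also \cite{LST}). Other windows which have been treated include
totally positive functions \cite{GS,GRS} and rational functions \cite{BKL}.
All these results depend on the particular form of the window.

The windows in (2) are those whose Bargmann transform $\V g$ is a polynomial.
In \cite{To}, Toft places them at the bottom of a scale of test function spaces
which are described by the growth of $\V g$. This scale contains
\begin{equation}\label{Scale}
\mH _{0,\flat _1}(\R )\subseteq \mH _{\flat _1}(\R )\subseteq
\mH _{0,\frac 12}(\R )\subseteq \Sigma _1(\R ).
\end{equation}
The first three are Pilipovi\'c spaces. They correspond to exponential type
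zero, finite exponential type, and minimal type of order two, respectively. The
second one is also Gr\"ochenig's space $\mathcal S_C$ of compactly supported
superpositions of Gaussians. The last one is the Gelfand-Shilov space of all
$g$ such that $g$ and $\widehat g$ decay faster than any exponential. Our aim
is to treat the frame problem at irrational densities for arbitrary windows in
these spaces.

\medspace

We study $g$ together with its complex time-frequency shifts
$$
g_\eta (t)=e^{\eta _1t}g(t-i\eta _2),\qquad \eta \in \R ^2 .
$$
Let $\Gamma =D\cdot \Lambda$ be the adjoint lattice, and let $2N(\eta )$ be the
logarithm of the Fuglede-Kadison determinant of the Gram matrix of
$\mG (g_\eta ,\Gamma )$. In Section \ref{sec2} we show that $N$ is convex or
identically $-\infty$. For $g\in \Sigma _1(\R )$ and irrational $D>1$ we prove
that
$$
\mG (g,\Lambda )\ \text{is a frame}
\quad \Longleftrightarrow \quad
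N\ \text{is finite, and differentiable at}\ 0
$$
(Theorem \ref{ThmCrit}). In Section \ref{sec3} we find the structure of the
obstruction. If $N$ is finite, then the set of $\eta$ for which
$\mG (g_\eta ,\Lambda )$ is not a frame is exactly the set of corners of a
function
$$
\rho (\eta )=\max _{\gamma \in \Gamma}\big ( \scal \gamma \eta +c_\gamma \big ) ,
$$
and $N-\rho$ is still convex (Theorem \ref{ThmTrop}). A failure of the frame
property is therefore never isolated. It propagates to infinity along a
polygonal curve, and forces a definite amount of growth on $\V g$.

In Section \ref{sec4} this is turned into explicit criteria. A non-zero
$g\in \mH _{\flat _1}(\R )$ has an indicator diagram, which is a compact convex
set $K$ in phase space. We prove that, for irrational $D>1$, \emph{all windows
with diagram $K$ generate frames if and only if $K$ is not of the form $K'+P$,
where $K'$ is convex and $P$ is a segment or polygon with vertices in $\Gamma$}
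(Theorem \ref{ThmDiagram}). Proposition \ref{Intro} (2) is contained in the case
$K=\{ 0\}$. We also show that every non-zero window in
$\mH _{0,\frac 12}(\R )$ generates a complete system on every lattice of density
larger than one (Theorem \ref{ThmCompl}). For related completeness results on
rational lattices, see \cite{GHR}.

Section \ref{sec5} contains some consequences. Every non-zero window in
$\mH _{0,\flat _1}(\R )$ generates a frame on every lattice of irrational
density larger than one, while for each lattice this fails for some window in
the next space in \eqref{Scale}. We also obtain a sharp frame criterion which
only involves pointwise bounds of Hardy type on $g$ and $\widehat g$.

\medspace

The guiding idea is borrowed from Avila's global theory of quasi-periodic
Schr\"odinger operators \cite{Av}, where uniform hyperbolicity is detected by
the regularity of a complexified Lyapunov exponent. We use its extension to
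matrix cocycles by Avila, Jitomirskaya and Sadel \cite{AJS}, and an
interpolation argument which goes back to Jitomirskaya \cite{Ji}. The function
$N$ is an analogue of the Ronkin function of an amoeba \cite{PR}. The matrices
which arise from Gabor systems have infinite range and more rows than columns,
so that no transfer matrices are given. A main step is to construct them.

%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries}\label{sec1}
%%%%%%%%%%%%%%%%%%%%%%%

This section collects the background material. We first describe the window
spaces, then pass from Gabor systems to families of infinite matrices, and end
with some facts on cocycles. The notation $A\lesssim B$ stands for $A\le CB$
with a constant $C$, and $A\asymp B$ for $A\lesssim B\lesssim A$.

\subsection{Window spaces and the Bargmann transform}

The space $\Sigma _1(\R )$ consists of all entire functions $g$ such that
$\sup _{|y|\le r}|g(t+iy)|\lesssim e^{-r|t|}$, $t\in \R$, for every $r>0$.
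The Bargmann transform of $g$ is
$$
G(z)=\V g(z)=\pi ^{-\frac 14}\int e^{-\frac 12(z^2+t^2)+\sqrt 2zt}g(t)\, dt .
$$
The map $\V$ is unitary from $L^2(\R )$ to the space of entire functions in
$L^2(\pi ^{-1}e^{-|z|^2}d\lambda (z))$, and $\V \phi =1$. Up to a unimodular
constant,
\begin{equation}\label{FockShift}
\V (\pi (x,\xi )g)(z)=e^{z\overline a-|a|^2/2}G(z-a),\qquad
a=2^{-\frac 12}(x-i\xi ).
\end{equation}
By \cite{To}, $\V$ maps $\mH _{\flat _1}(\R )$ ($\mH _{0,\flat _1}(\R )$)
bijectively to the entire functions with $|G(z)|\lesssim e^{r|z|}$ for some
(for every) $r>0$. It maps $\mH _{0,\frac 12}(\R )$ bijectively to those with
$|G(z)|\lesssim e^{r|z|^2}$ for every $r>0$.

Let $v\not \equiv -\infty$ be subharmonic on $\R ^2$ with
$v(\eta )\le C(1+|\eta |)$. Its \emph{indicator}
$$
h_v(\eta )=\limsup _{R\to \infty ,\ \eta '\to \eta}R^{-1}v(R\eta ')
$$
is subharmonic and positively homogeneous. Hence it is the support function
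$h_K(\eta )=\max _{a\in K}\scal a\eta$ of a non-empty compact convex set $K$.
We have $v\le h_v+o(|\eta |)$. Put
$$
\widetilde \eta =\sqrt 2(\eta _1-i\eta _2).
$$
The \emph{diagram} $K(g)$ of $g\in \mH _{\flat _1}(\R )\setminus 0$ is the set
$K$ which corresponds to $v(\eta )=\log |G(\widetilde \eta )|$. Up to a scaling,
it is P\'olya's conjugate indicator diagram of $G$. In this case one may keep
$\eta '=\eta$ in the definition of $h_v$, and every non-empty compact convex set
is a diagram (see \cite{Lev}). By \eqref{FockShift} we have
$K(\pi (a)g)=a+K(g)$. If $g=\int \pi (a)\phi \, d\mu (a)$ for a compactly
supported measure $\mu$, then $K(g)$ lies in the convex hull of the support of
$\mu$.

\subsection{Gabor systems and complex shifts}

From now on $\Lambda$ is a lattice of density $D>1$,
$$
\Gamma =D\cdot \Lambda ,\qquad \alpha =1/D\qquad \text{and}\qquad
g\in \Sigma _1(\R ).
$$
Let $A_g$ be the positive operator on $\ell ^2(\Gamma )$ given by
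$$
(A_gc,c)=\Big \Vert \sum _{\gamma \in \Gamma}c_\gamma \pi (\gamma )g
\Big \Vert _{L^2}^2 .
$$
It depends continuously on $g$ with respect to the norm
$\nm g{M^1}=\int |G(z)|e^{-|z|^2/2}\, d\lambda (z)$. By the duality principle,
$\mG (g,\Lambda )$ is a frame if and only if $A_g$ is invertible
(see \cite{RS,Gr1}). We set
$$
\mathsf d(g)=\tfrac 12((\log A_g)\delta _0,\delta _0)\in [-\infty ,\infty )
\qquad \text{and}\qquad N(\eta )=\mathsf d(g_\eta ).
$$
Then $\mathsf d(g)\le \log \nm g{L^2}$ by Jensen's inequality. A time-frequency
shift of $g$ conjugates $A_g$ by a diagonal unitary operator. It therefore
changes neither $\mathsf d(g)$ nor the frame property.

We call $\eta$ \emph{regular} if $\mG (g_\eta ,\Lambda )$ is a frame, and
\emph{singular} otherwise. Since $A_{g_\eta}$ is real analytic in $\eta$, the
regular set is open, and $N$ is finite and smooth there. Since
$(g_\eta )_{\eta '}$ is a unimodular multiple of $g_{\eta +\eta '}$, any point
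can be moved to the origin.

For $w=\eta _1-i\eta _2$, let $g^w(t)=e^{w^2/2+wt}g(t+w)$. Then $w\mapsto g^w$
is holomorphic with values in $\Sigma _1(\R )$, and $g^w$ is a unimodular
multiple of a time-frequency shift of $e^{-|\eta |^2/2}g_\eta$. Hence
\begin{equation}\label{uDef}
\V g^w(z)=G(z+\widetilde \eta ),\qquad
u(\eta )\equiv N(\eta )-\tfrac 12|\eta |^2=\mathsf d(g^w),
\end{equation}
where the first formula follows by a change of variables.

\subsection{Rectangular coordinates}\label{subsecRect}

For $S\in SL(2,\R )$, let $\mu$ be a metaplectic operator such that
$\mu \pi (z)=\pi (Sz)\mu$. It is a homeomorphism on $\Sigma _1(\R )$. By
analytic continuation in $z$, $\mu g_\eta$ is a unimodular multiple of
$(\mu g)_{S^{-T}\eta}$. Thus the change from $(g,\Lambda ,\eta )$ to
$(\mu g,S\Lambda ,S^{-T}\eta )$ preserves $N$, regularity and the pairing
$\scal \gamma \eta$. We may therefore arrange that
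\begin{equation}\label{Rect}
\Gamma =\Z \times \tfrac {2\pi}\alpha \Z ,\qquad
\Lambda =\alpha \Z \times 2\pi \Z .
\end{equation}
Any prescribed primitive $\gamma \in \Gamma$ can be sent to $(0,2\pi /\alpha )$.
Then the level lines of $\scal \gamma \eta$ become horizontal.

Assume \eqref{Rect}. For $x\in \C$ and $k\in \Z$, let
$$
v_k(x)=\{ g(x+\alpha j-k)\} _{j\in \Z},\qquad
T(x)c=\sum _kc_kv_k(x).
$$
If $\omega$ is a real Lipschitz function on $\R$ and $t_j=\re x+\alpha j$, then
we use the norms
$$
\nm c\omega ^2=\sum _k|c_k|^2e^{2\omega (k)},\qquad
\nm y\omega ^2=\alpha \sum _j|y_j|^2e^{2\omega (t_j)}
$$
on the domain and target of $T(x)$, and the induced norms on exterior powers.
The corresponding spaces are denoted by $\ell ^2_\omega$, and $T(x)$ is bounded
between them. The index $a\in \R$ stands for the weight $\omega (t)=at$, and the
index $0$ is omitted. We note that
\begin{equation}\label{Cov}
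e^{\eta _1t_j}v_k(x)_j=e^{\eta _1k}g_\eta (t_j-k)\quad \text{when}\quad
\im x=-\eta _2 .
\end{equation}
Furthermore, $v_{k+1}(x)=v_k(x-1)$, and replacing $x$ by $x+\alpha$ only shifts
the index $j$. The mean value over a period of an $\alpha$-periodic function of
$s\in \R$ is denoted by $\E$.

If the $m_k$ are $\alpha$-periodic, then
$$
\Big \Vert \sum _km_kg(\, \cdot \, -k)\Big \Vert _{L^2}^2
=\E \, \Vert T(s)\{ m_k(s)\} \Vert ^2 .
$$
Hence $A_g$ is the direct integral of $A(s)=T(s)^*T(s)$, and
\begin{equation}\label{Fibre}
N(0)=\tfrac 12\, \E \, ((\log A(s))\delta _0,\delta _0).
\end{equation}
The next lemma is essentially known (cf. \cite{Gr2,GRS}).

\begin{lemma}\label{LemReg}
Assume \eqref{Rect}. Then the following conditions are equivalent:
\begin{enumerate}
\item $\eta$ is regular;
\item $\nm c{\eta _1}\lesssim \nm {T(x)c}{\eta _1}$ for
$c\in \ell ^2_{\eta _1}$, uniformly on the line $\im x=-\eta _2$;
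\item if $\im x=-\eta _2$, $T(x)c=0$ and $\{ c_ke^{\eta _1k}\}$ is bounded, then
$c=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{Cov} we may take $\eta =0$. The direct integral shows that (1) and (2)
are equivalent. If $\omega$ has Lipschitz constant $\ep \le 1$, then the row and
column sums of the matrix
$$
|g(t_j-k)|\cdot |e^{\omega (t_j)-\omega (k)}-1|
$$
are $O(\ep )$. A lower bound for $T(s)$ on $\ell ^2$ or $\ell ^\infty$ therefore
remains true with the weights $\omega (t)=-\ep |t-m|$, for small $\ep$ and all
$m$. In particular, (2) implies (3).

Assume (3). Then $\nm c{\ell ^\infty}\lesssim \nm {T(s)c}{\ell ^\infty}$
uniformly in $s$. Otherwise, after translations, there would be
$s_n\in [0,\alpha ]$ and $c^n$ with $\nm {c^n}{\ell ^\infty}=1$,
$|c^n_0|\ge \frac 12$ and $T(s_n)c^n\to 0$, and a limit point would violate (3).
Hence $|c_m|\lesssim \sup _je^{-\ep |t_j-m|}|(T(s)c)_j|$. Squaring and summing
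over $m$ gives (2).
\end{proof}

\subsection{Analytic cocycles}

Let $\alpha$ be irrational, and let $M$ be holomorphic and $\alpha$-periodic on
a horizontal strip, with values in $GL(r,\C )$. Put
$M_n(x)=M(x-n+1)\cdots M(x)$, extended to $n\le 0$ as a cocycle. Let
$L_1(y)\ge \dots \ge L_r(y)$ be the Lyapunov exponents on the line $\im x=-y$.
The sums $L^k=L_1+\dots +L_k$ are convex in $y$. The cocycle is
\emph{hyperbolic} on the line if $\C ^r$ splits continuously into two invariant
subbundles which are uniformly exponentially contracted as $n\to -\infty$ and as
$n\to +\infty$, respectively. These are the unstable and the stable bundle.

\begin{prop}\label{PropCoc}
With $L_0=\infty$ and $L_{r+1}=-\infty$, the following is true on the line
$\im x=-y$:
\begin{enumerate}
\item $M$ is hyperbolic if and only if no orbit $\{ M_n(x)\xi \} _{n\in \Z}$
with $\xi \neq 0$ is bounded;
\item if $L_k(y)>0>L_{k+1}(y)$ and $L^k$ is affine near $y$, then $M$ is
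hyperbolic.
\end{enumerate}
\end{prop}

Here (1) is the theorem of Sacker and Sell \cite{SS} for a minimal base. In (2),
\cite[Theorem 1.2]{AJS} gives a continuous dominated splitting of index $k$. The
growth rates on its two parts are uniform by unique ergodicity \cite{Fu}.

%%%%%%%%%%%%%%%%%%%%%%%
\section{Characterization of Gabor frames by a convex function}\label{sec2}
%%%%%%%%%%%%%%%%%%%%%%%

The purpose of this section is to show that the frame property can be read off
from $N$. The subdifferential of $N$ is denoted by $\partial N$.

\begin{thm}\label{ThmCrit}
Let $g\in \Sigma _1(\R )$ and let $\Lambda$ have density $D>1$. Then the
following is true:
\begin{enumerate}
\item either $N\equiv -\infty$, or $N$ is finite and convex and
$N(\eta )-\frac 12|\eta |^2$ is subharmonic;
\item if $D$ is irrational, then $\mG (g,\Lambda )$ is a frame if and only if
$N$ is finite, and differentiable at the origin. Moreover, there is a
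$\kappa >0$, depending only on $\Lambda$, such that if $N$ is finite, then
$\partial N(\eta )$ has diameter at least $\kappa$ at every singular $\eta$.
\end{enumerate}
\end{thm}

The proof relies on three lemmas. In these we assume \eqref{Rect}, and put
$$
\Phi _n(x)=v_1(x)\wedge \dots \wedge v_n(x).
$$
The first lemma is a limit theorem of Szeg\H o type.

\begin{lemma}\label{LemSzego}
The numbers
$$
N_n(\eta )=\tfrac 1n\, \E \log \nm {\Phi _n(s-i\eta _2)}{\eta _1}
-\tfrac 12(n+1)\eta _1
$$
satisfy $N_{2n}\le N_n$ and $N=\lim N_n=\inf N_n$.
\end{lemma}

\begin{proof}
By \eqref{Cov} we may take $\eta =0$. Then
$\Vert \Phi _n(s)\Vert ^2=\det A_n(s)$, where $A_n$ is the compression of $A$ to
$1\le k\le n$. The entries of $A(s)$ decay exponentially off the diagonal.
Hence $\frac 1n\E \operatorname{tr}p(A_n)$ tends to
$\E (p(A)\delta _0,\delta _0)$ for polynomials $p$, and thereby for continuous
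$p$. Take $p(t)=\log (t+\ep )$ with $\ep >0$. The sequence
$\E \log \det (A_n+\ep )$ is subadditive for $\ep \ge 0$, by Fischer's
inequality, so that the limit is an infimum over $n$. The result follows from
\eqref{Fibre} by taking the infimum also over $\ep$.
\end{proof}

\begin{lemma}\label{LemConv}
Let $I$ be an open interval. Let $\Psi$ be holomorphic for $-\im x\in I$, with
values in $\bigwedge ^n\ell ^2_a$ for every $a\in \R$, and assume that
$\Psi (x+\alpha )$ is obtained from $\Psi (x)$ by shifting $j$ as above. Then
$$
\psi (\eta )=\E \log \nm {\Psi (s-i\eta _2)}{\eta _1}
$$
is convex on $\R \times I$, or identically $-\infty$.
\end{lemma}

\begin{proof}
Multiply the coordinate $j$ in each factor by $e^{\zeta (x+\alpha j)}$. This
gives a holomorphic function of $(\zeta ,x)$. The logarithm of its unweighted
norm is $\log \nm {\Psi (x)}{\re \zeta}-n\im \zeta \im x$. By averaging over
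real translations of $x$ it follows that
$$
\psi (\re \zeta ,-\im x)-n\im \zeta \im x
$$
is plurisubharmonic. Let $\zeta =\eta _1+e_1z$ and $x=-i(\eta _2+e_2z)$, where
$e\in \R ^2$. Then $\im \zeta \im x$ is harmonic in $z$. Hence
$\psi (\eta +e\re z)$ is subharmonic in $z$. This means that $\psi$ is convex or
identically $-\infty$ along every line.
\end{proof}

\begin{lemma}\label{LemUpper}
Let $\alpha$ be irrational and let $N$ be finite. Let $a,b,y\in \R$, and let
$\omega (t)=at$ for $t\le 0$ and $\omega (t)=bt$ for $t\ge 0$. If $J$ is the set
of integers in $[-m_1,m_2]$, with or without $0$, then
$$
\log \Big \Vert \bigwedge _{k\in J}v_k(x)\Big \Vert _\omega
\le \sum _{k\in J}\omega (k)+m_1N(a,y)+m_2N(b,y)+o(m_1+m_2),
$$
uniformly on the line $\im x=-y$.
\end{lemma}

\begin{proof}
The norm of an exterior product of vectors is at most the product of the norms
of any blocks into which it is divided. The normalized columns
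$$
\{ e^{\omega (t_j)-\omega (k)}v_k(x)_j\} _j
$$
are uniformly bounded in $\ell ^2$. By symmetry it suffices to consider the
indices $k>0$. As $k\to \infty$, the normalized columns differ by $o(1)$ in
$\ell ^2$ from those of the linear weight $bt$.

Fix $p,L>0$, with $p$ an integer. The function
$$
\varphi (s)=\max \big ( -L,\log \nm {\Phi _p(s-iy)}b-\tfrac 12bp(p+1)\big )
$$
is continuous and $\alpha$-periodic. The logarithm of the norm of the normalized
block $lp<k\le (l+1)p$ is at most $\varphi (\re x-lp)+o(1)$ as $l\to \infty$. By
uniform distribution, the sum over all blocks is at most
$m_2p^{-1}\E \varphi +o(m_2)$, uniformly in $x$. Now let $L\to \infty$, then
$p\to \infty$, and apply Lemma \ref{LemSzego}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmCrit}]
By Lemmas \ref{LemSzego} and \ref{LemConv}, $N$ is a decreasing limit of
functions which are convex or identically $-\infty$. Next, let the window
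depend holomorphically on a parameter. Then $N_n(0)$ is subharmonic in that
parameter, and hence so is $N(0)$. We apply this to $\mu g^w$, where $\mu$ is a
metaplectic operator which gives \eqref{Rect}. In view of \eqref{uDef}, this
proves (1).

It remains to estimate $\partial N$ at a singular point, which we take to be the
origin. Assume \eqref{Rect}, and put
\begin{align*}
\Delta _1(\ep )&=N(\ep ,0)+N(-\ep ,0)-2N(0),\\
\Delta _2(\ep )&=N(0,\ep )+N(0,-\ep )-2N(0).
\end{align*}
We shall reach a contradiction from the assumption that
\begin{equation}\label{SmallCorner}
\Delta _1(\ep _1)<\frac {\ep _1}3\quad \text{and}\quad
\Delta _2(\ep _2)<\frac {2\pi \ep _2}{3\alpha}
\end{equation}
for some $\ep _1,\ep _2>0$. It then follows that $\partial N(0)$ has width at
least $\frac 13$ in one of the coordinate directions, which gives (2).

By Lemma \ref{LemReg} and a translation, there are $s_0\in \R$ and a bounded $c$
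with $T(s_0)c=0$ and $c_0=1$. Let $q$ run through the denominators of the
convergents of $1/\alpha$, and let $n=3q$.

\emph{Step 1: $\Phi _n$ is small at $q$ points.} Let $-2q\le l<-q$ and
$J=\{ l+1,\dots ,l+n\}$. Then $0\in J$, and $|k|>q$ when $k\notin J$. With
$v_k=v_k(s_0)$, the equation for $c$ gives
$$
F\equiv \Phi _n(s_0-l)=\bigwedge _{k\in J}v_k
=\pm \Big ( \sum _{k\notin J}c_kv_k\Big ) \wedge
\bigwedge _{k\in J\setminus 0}v_k .
$$
Let $\omega (t)=\ep _1|t|$. The sum in the parentheses has norm
$O(e^{-\ep _1q})$ in $\ell ^2_{-\omega}$. By the Cauchy-Schwarz inequality,
$\Vert F\Vert ^2\le \nm F\omega \nm F{-\omega}$. We apply Lemma \ref{LemUpper}
to both factors, using the last expression for $F$ in the second one. The sums
of $\omega (k)$ cancel, and we get
$$
2\log \Vert F\Vert \le n\big ( N(\ep _1,0)+N(-\ep _1,0)\big ) -\ep _1q+o(n).
$$
By \eqref{SmallCorner} there is a $\delta >0$ such that, for large $q$,
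\begin{equation}\label{SmallPts}
\Vert \Phi _n(p)\Vert \le e^{n(N(0)-\delta )},\qquad
p\in X\equiv \{ s_0-l\, ;\, -2q\le l<-q\} +\alpha \Z .
\end{equation}

\emph{Step 2: $\Phi _n$ is small on the whole real line.} Let
$$
\Pi (z)=\prod _{-2q\le l<-q}2\sin \big ( \pi (z-s_0+l)/\alpha \big ) ,
$$
which has simple zeros at $X$. We have
$\E \log |2\sin (\pi (s+iy)/\alpha )|=\pi |y|/\alpha$. By uniform distribution,
$$
\log |\Pi (z)|=\pi q\ep _2/\alpha +o(q)\quad \text{when}\quad |\im z|=\ep _2.
$$
By truncating $\log |2\sin |$ from below we get in the same way
$$
|\Pi (s)|+|\Pi (s)/(s-p)|\le e^{o(q)},\qquad s\in \R ,\ p\in X.
$$
The choice of $q$ implies that the points in $X$ are $\alpha /(2q)$-separated.
The factors of $\Pi '(p)$ which come from points within distance $\ep$ of $p$
therefore contribute at least $-Cq\ep \log (1/\ep )$ to $\log |\Pi '(p)|$, for
small $\ep$. Uniform distribution applies to the other factors, and we get
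$|\Pi '(p)|\ge e^{-o(q)}$.

Let $\chi (z)=z^{-1}e^{-z^2+ibz}$, where $b\in \R$ is determined by
$$
nN(0,\ep _2)+b\ep _2=nN(0,-\ep _2)-b\ep _2 .
$$
For real $s\notin X$, the residue theorem in the strip
$\Omega =\{ |\im z|<\ep _2\}$ gives
$$
\frac {\Phi _n(s)}{\Pi (s)}
=\frac 1{2\pi i}\int _{\partial \Omega}
\frac {\Phi _n(z)\chi (z-s)}{\Pi (z)}\, dz
-\sum _{p\in X}\frac {\Phi _n(p)\chi (p-s)}{\Pi '(p)} .
$$
We estimate the integral by Lemma \ref{LemUpper} and the sum by
\eqref{SmallPts}. This gives
$$
\Vert \Phi _n(s)\Vert \le e^{nN(0)+o(n)}
\Big ( e^{n(\Delta _2(\ep _2)/2-\pi \ep _2/(3\alpha ))}+e^{-n\delta}\Big )
$$
uniformly in $s$. By \eqref{SmallCorner} we get $N_n(0)<N(0)$ for large $q$,
which contradicts Lemma \ref{LemSzego}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%
\section{The structure of the singular set}\label{sec3}
%%%%%%%%%%%%%%%%%%%%%%%

Here we prove that the singular points form a tropical curve, and that the
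corresponding piecewise affine function can be split off from $N$.

\begin{thm}\label{ThmTrop}
Let $g\in \Sigma _1(\R )$, let $\Lambda$ have irrational density $D>1$, and
assume that $N$ is finite. Then there is a real-valued function
\begin{equation}\label{rhoDef}
\rho (\eta )=\max _{\gamma \in \Gamma}\big ( \scal \gamma \eta +c_\gamma \big ) ,
\qquad c_\gamma \in [-\infty ,\infty ),
\end{equation}
where finitely many $\gamma$ suffice on each bounded set, such that the
following is true:
\begin{enumerate}
\item $\mG (g_\eta ,\Lambda )$ is a frame if and only if $\rho$ is
differentiable at $\eta$;
\item $N-\rho$ is convex, and $N(\eta )-\rho (\eta )-\frac 12|\eta |^2$ is
subharmonic.
\end{enumerate}
\end{thm}

We keep the hypotheses of the theorem throughout the section. A convex function
is differentiable almost everywhere, so by Theorem \ref{ThmCrit} almost every
point is regular.

We first work locally, assuming \eqref{Rect}. Let $a<b$, and let $I$ be an open
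interval such that $(a,y)$ and $(b,y)$ are regular for all $y\in I$. Put
$$
Q=(a,b)\times I,\qquad \Omega =\{ x\in \C \, ;\, -\im x\in I\} ,\qquad
\omega (t)=\min (at,bt),
$$
and
$$
E_{a,b}(x)=\{ c\in \ell ^2_\omega \, ;\, T(x)c=0\} ,\qquad x\in \Omega .
$$

\begin{lemma}\label{LemBundle}
The dimension $r$ of $E_{a,b}(x)$ is finite and independent of $x\in \Omega$.
There is a basis $c^1(x),\dots ,c^r(x)$ which is holomorphic and
$\alpha$-periodic on $\Omega$.
\end{lemma}

\begin{proof}
Let $c^+$ and $c^-$ be the parts of $c\in \ell ^2_\omega$ with $k>0$ and
$k\le 0$. By Lemma \ref{LemReg},
$$
\nm c\omega \lesssim \nm {T(x)c^+}a+\nm {T(x)c^-}b .
$$
The two blocks of $T(x)$ in which $t_j$ and $k$ have opposite signs are
Hilbert-Schmidt for any exponential weights. Hence the right-hand side is at most
$C\nm {T(x)c}\omega +\Vert Bc\Vert$, where $B$ is compact. Thus $T(x)$ is a
holomorphic family of operators on $\ell ^2_\omega$ with closed ranges and
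finite-dimensional kernels.

For such a family, the dimension of the kernel is constant outside a discrete
set, where it is larger. This set is invariant under translations by the dense
group $\Z +\alpha \Z$, so it is empty. The kernels therefore form a holomorphic
vector bundle over the annulus $\Omega /\alpha \Z$. Such a bundle is trivial
\cite[Theorem 30.4]{Fo}.
\end{proof}

The shift $(\sigma c)_k=c_{k+1}$ maps $E_{a,b}(x)$ onto $E_{a,b}(x-1)$. Let
$M(x)\in GL(r,\C )$ be its matrix in the bases above, and let $L_j$ be the
Lyapunov exponents of $M$. We define
\begin{align*}
p_{a,b}(\eta )&=r\eta _1+\E \log |\det M(s-i\eta _2)|,\\
\rho _{a,b}(\eta )&=\sum _{j=1}^r\max (0,\eta _1+L_j(\eta _2))
=\max _{0\le k\le r}\big ( k\eta _1+L^k(\eta _2)\big ) .
\end{align*}
These functions do not depend on the choice of basis, and $\rho _{a,b}$ is
convex. Since $\det M$ has no zeros, it equals $e^{2\pi imx/\alpha +f(x)}$ for
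some $m\in \Z$ and some $\alpha$-periodic holomorphic $f$. Hence $p_{a,b}$ is
affine, with gradient $(r,2\pi m/\alpha )\in \Gamma$.

\begin{lemma}\label{LemLocal}
With the notation above, the following is true:
\begin{enumerate}
\item if $(e,y)\in Q$ is regular, then $p_{a,b}=p_{a,e}+p_{e,b}$, and
$\rho _{a,b}=p_{a,e}$ near $(e,y)$;
\item $\rho _{a,b}$ is locally of the form \eqref{rhoDef} in $Q$, and it is
differentiable exactly at the regular points;
\item $N-\rho _{a,b}$ is convex in $Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $a<e<b$. A solution of $T(x)c=0$ for which $\{ c_ke^{ek}\}$ is bounded
belongs to $E_{a,b}(x)$. For $c\in E_{a,b}(x)$, the sequence $\{ c_ke^{ek}\}$ is
bounded if and only if $\{ e^{en}\nm {\sigma ^nc}\omega \}$ is bounded. By Lemma
\ref{LemReg} and Proposition \ref{PropCoc} (1), it follows that
\begin{equation}\label{RegHyp}
(e,y)\ \text{is regular}\quad \Longleftrightarrow \quad
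e^eM\ \text{is hyperbolic on}\ \im x=-y .
\end{equation}

Assume that this holds. If $c$ is in the unstable bundle, then $c_ke^{ek}$ decays
exponentially as $k\to -\infty$, so that $c\in E_{a,e}(x)$. Conversely, if
$c\in E_{a,e}(x)$ and $\omega '(t)=\min (at,et)$, then
$$
e^{en}\nm {\sigma ^nc}\omega \le \nm c{\omega '},\qquad n\le 0,
$$
so that $c$ is in the unstable bundle. In the same way the stable bundle is
$E_{e,b}$. Hence
\begin{equation}\label{Split}
E_{a,b}=E_{a,e}\oplus E_{e,b}
\end{equation}
on this line, and on all nearby lines. The first summand carries exactly the
exponents with $e+L_j>0$. Since the $L_j$ are continuous, (1) follows.

By (1), the convex function $\rho _{a,b}$ is affine with gradient in $\Gamma$
near each point of a dense set. It is the supremum of these affine functions,
and its gradients are locally bounded. Hence it is locally of the form
\eqref{rhoDef}. Assume that it is differentiable at $(e,y)$. Then it is affine
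near this point, and $e+L_k(y)>0>e+L_{k+1}(y)$ for some $k$. Thus $L^k$ is affine
near $y$, and $(e,y)$ is regular by Proposition \ref{PropCoc} (2) and
\eqref{RegHyp}. This gives (2).

In order to prove (3), we define
$$
y_m(c)=\sum _{k\le m}c_kv_k(x)=-\sum _{k>m}c_kv_k(x),\qquad c\in E_{a,b}(x).
$$
The first series converges in $\ell ^2_{a'}$ when $a'\ge b$, and the second one
when $a'\le a$. Hence $y_m(c)\in \ell ^2_{a'}$ for every $a'$. Lemma
\ref{LemConv} therefore applies to
$$
\Psi _n(x)=\Phi _n(x)\wedge y_0(c^1(x))\wedge \dots \wedge y_0(c^r(x)).
$$
Let $(e,y)\in Q$ be regular and let $\im x=-y$. All implied constants below are
independent of $n$ and $\re x$. At the cost of a factor $\asymp 1$, we may
replace the $c^i$ by a periodic basis adapted to \eqref{Split}. If
$c\in E_{e,b}(x)$, then we replace $y_0(c)$ by $y_n(c)$. This does not change
$\Psi _n$, since the difference is in the span of $v_1,\dots ,v_n$.

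Each of the last $r$ factors is now $\pm T(x)$ applied to a sequence in
$\ell ^2_e$ which vanishes for $1\le k\le n$. This sequence is the part of $c$
with $k\le 0$ when $c\in E_{a,e}(x)$, and the part with $k>n$ when
$c\in E_{e,b}(x)$. By Lemma \ref{LemReg} (2), the distance from $T(x)c'$ to the
span of $v_1,\dots ,v_n$ is $\asymp \nm {c'}e$ for all $c'\in \ell ^2_e$ which
vanish for $1\le k\le n$. Consequently, $\nm {\Psi _n(x)}e/\nm {\Phi _n(x)}e$ is
comparable to the volume spanned by the truncated sequences in $\ell ^2_e$.

The map $c\mapsto c^-$ is injective on $E_{a,e}(x)$, because an element in its
kernel belongs to $\ell ^2_a$ and $(a,y)$ is regular. Similarly $c\mapsto c^+$ is
injective on $E_{e,b}(x)$. By continuity and periodicity, both maps are uniformly
bounded from below. The part of $c$ with $k>n$ has the norm
$e^{en}\nm {(\sigma ^nc)^+}e$. If $M'$ is the cocycle on $E_{e,b}$, then it
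follows that
$$
\nm {\Psi _n(x)}e\asymp \nm {\Phi _n(x)}e\, |\det (e^{en}M_n'(x))| .
$$
By Lemma \ref{LemSzego} and (1), the convex functions
$$
\tfrac 1n\, \E \log \nm {\Psi _n(s-i\eta _2)}{\eta _1}-\tfrac 12(n+1)\eta _1
$$
therefore converge to $N+p_{a,b}-\rho _{a,b}$ at every regular point in $Q$. The
latter function is continuous, and the regular points have full measure. Hence it
is convex, and (3) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmTrop}]
Let $J$ be a segment of length one which consists of singular points. At almost
every point of $J$, the restriction of $N$ to $J$ is differentiable. At such a
point $\partial N$ is a segment orthogonal to $J$, of length at least $\kappa$ by
Theorem \ref{ThmCrit}. The normal derivative of $N$ thus jumps by at least
$\kappa$, and the positive measure $\Delta N$ gives mass at least $\kappa$ to $J$.
Since $\Delta N$ is locally finite and has no atoms, only finitely many
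directions occur among such segments in a given disc.

Let $B_R$ be the disc of radius $R$ around the origin. Choose a primitive
$\gamma \in \Gamma$ such that $B_{R+3}$ contains no singular unit segment along
which $\scal \gamma \eta$ is constant. Pass to the corresponding coordinates in
Subsection \ref{subsecRect}. Every horizontal line which meets $\overline {B_R}$
then contains regular points on both sides of $\overline {B_R}$. Since the
regular set is open, $\overline {B_R}$ is covered by finitely many rectangles
$Q=(a,b)\times I$ as above, each containing $B_R\cap (\R \times I)$.

Consider two of these rectangles, with $a'\le a$. By Lemma \ref{LemLocal} (1) we
have $\rho _{a',b'}-\rho _{a,b}=p_{a',a}$ at the regular points of their
intersection, and hence on all of it. Here $p_{a,a}=0$. After successively adding
affine functions with gradients in $\Gamma$, the local functions therefore fit
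together into a function $\rho _R$ on $B_R$. It has the properties in Lemma
\ref{LemLocal} (2) and (3), also in the original coordinates.

Fix a regular point $\eta ^*$, and normalize $\rho _R$ to vanish near $\eta ^*$.
Let $p$ be the tangent plane of $N$ at $\eta ^*$. Since $\rho _R$ and $N-\rho _R$
are convex, we have $0\le \rho _R\le N-p$. A subsequence of $\rho _R$ thus
converges locally uniformly to a convex function $\rho$, and $N-\rho$ is convex.
On a fixed disc, all gradients belong to one finite subset of $\Gamma$, so that
$\rho$ has the form \eqref{rhoDef}. It is affine near each regular point. At a
singular point, $\partial \rho _R$ contains two different points of $\Gamma$ for
all large $R$, and hence so does $\partial \rho$. This gives (1).

Finally, $\Delta (N-\rho )$ is a positive measure. On the regular set it equals
$\Delta N$, and $\Delta N\ge 2\, d\eta$ by Theorem \ref{ThmCrit}. Since the
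singular set has Lebesgue measure zero, we get
$\Delta (N-\rho )\ge 2\, d\eta$, and (2) follows.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%
\section{Gabor systems with windows in Pilipovi\'c spaces}\label{sec4}
%%%%%%%%%%%%%%%%%%%%%%%

We now combine the previous results with the growth conditions on the Bargmann
transform. A \emph{$\Gamma$-polygon} is the convex hull of a finite subset of
$\Gamma$ with at least two points. In particular, segments are allowed. It is a
\emph{summand} of $K$ if $K$ is its sum with some compact convex set.

\begin{thm}\label{ThmDiagram}
Let $\Lambda$ have irrational density $D>1$, let $\Gamma =D\cdot \Lambda$, and
let $K\subseteq \R ^2$ be non-empty, compact and convex. Then the following
conditions are equivalent:
\begin{enumerate}
\item $\mG (g,\Lambda )$ is a frame for every
$g\in \mH _{\flat _1}(\R )\setminus 0$ with $K(g)=K$;
\item no $\Gamma$-polygon is a summand of $K$.
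\end{enumerate}
\end{thm}

\begin{thm}\label{ThmCompl}
Let $g\in \mH _{0,\frac 12}(\R )\setminus 0$, and let $\Lambda$ be any lattice of
density $D>1$. Then $N$ is finite, and $\mG (g,\Lambda )$ is complete in
$L^2(\R )$.
\end{thm}

Both proofs use that suitable complex shifts of $g$ are close to Gaussians. We
find them by an argument in the spirit of Wiman and Valiron. Recall that $u$ is
given by \eqref{uDef}.

\begin{lemma}\label{LemGauss}
There are constants $\delta \in (0,\frac 14)$ and $C$, depending only on
$\Lambda$, with the following property. Let $g\in \mH _{0,\frac 12}(\R )$ and
$G(z_1)\neq 0$, and let $z_0$ be a maximum point of
$|G(z)|e^{-\delta |z-z_1|^2}$. Then there is an $\eta$ such that
$$
|\widetilde \eta -z_1|\le |z_0-z_1|\quad \text{and}\quad
u(\eta )\ge \log |G(z_1)|-C .
$$
\end{lemma}

\begin{proof}
Consider the windows $f$ such that $\V f(0)=1$ and
$|\V f(z)|\le e^{\delta |z|^2}$. By Montel's and Liouville's theorems and
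dominated convergence, they tend uniformly to $\phi$ in $M^1$ as $\delta \to 0$.
The operator $A_\phi$ is invertible by Proposition \ref{Intro} (1). Hence we may
fix $\delta$ and $C$ such that $\mathsf d(f)\ge -C$ for all such $f$.

Let $b=2\delta \overline {(z_0-z_1)}$. By the choice of $z_0$, the window $f$
with
$$
\V f(z)=e^{-bz}G(z_0+z)/G(z_0)
$$
is of this kind. Define $\eta$ by
$\widetilde \eta =z_0-\overline b=z_1+(1-2\delta )(z_0-z_1)$. By
\eqref{FockShift} and \eqref{uDef}, $f$ is a unimodular multiple of a
time-frequency shift of $e^{|b|^2/2}G(z_0)^{-1}g^w$. Thus
\begin{align*}
u(\eta )&\ge \log |G(z_0)|-\tfrac 12|b|^2-C\\
&\ge \log |G(z_1)|+(\delta -2\delta ^2)|z_0-z_1|^2-C,
\end{align*}
and the result follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmCompl}]
The maximum in Lemma \ref{LemGauss} is attained, since $G$ has minimal type of
order two. Hence $N$ is finite at one point, and therefore everywhere, by Theorem
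\ref{ThmCrit} (1).

Assume \eqref{Rect}, and let $f\in L^2(\R )$ be orthogonal to $\mG (g,\Lambda )$.
By periodization, $T(s)\{ \overline {f(s-k)}\} _k=0$ for almost every $s$. Since
$N(0)>-\infty$, \eqref{Fibre} shows that $\delta _0$ is orthogonal to the kernel
of $T(s)$ for almost every $s$. Hence $f=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmDiagram}]
Let $K(g)=K$. We first show that $h_u=h_K$. Since
$\log |G(\widetilde \eta )|\le h_K(\eta )+o(|\eta |)$ and $h_K$ is subadditive,
\eqref{uDef} gives
$$
u(\eta )\le \log \nm {g^w}{L^2}\le h_K(\eta )+o(|\eta |).
$$
Conversely, for a given $\eta$, choose $R_n\to \infty$ such that
$R_n^{-1}\log |G(R_n\widetilde \eta )|$ tends to $h_K(\eta )$. Apply Lemma
\ref{LemGauss} with $z_1=R_n\widetilde \eta$. Since $G$ has exponential type,
$$
\delta |z_0-z_1|^2\le \log |G(z_0)|-\log |G(z_1)|\lesssim R_n+|z_0-z_1|,
$$
so that $|z_0-z_1|=o(R_n)$. Hence $h_u(\eta )\ge h_K(\eta )$.

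Assume that $\mG (g,\Lambda )$ is not a frame. By Theorem \ref{ThmCompl} we may
apply Theorem \ref{ThmTrop}. The function $\rho$ is not affine, since it has a
corner at the origin. The function $v=u-\rho$ is subharmonic, so that its mean
values over the circles $|\eta |=R$ increase with $R$. The mean values of $\rho$
are therefore at most $O(R)$. If $c_\gamma$ and $c_{\gamma '}$ in \eqref{rhoDef}
are finite, then these mean values are at least
$\pi ^{-1}|\gamma -\gamma '|R-O(1)$. Consequently only finitely many $c_\gamma$
are finite, and $\rho =h_P+O(1)$ for a $\Gamma$-polygon $P$. We have
$v\le C(1+|\eta |)$, so that $h_v=h_{K'}$ for some compact convex set $K'$. Now
$$
h_K=h_u=h_v+h_P=h_{K'}+h_P,
$$
that is, $K=K'+P$. This shows that (2) implies (1).

Assume instead that $K=K'+P$, where $P$ is a $\Gamma$-polygon with vertex set
$W$. Choose $f$ with $K(f)=K'$, and let $g=\sum _{\gamma \in W}\pi (\gamma )f$.
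For all directions $\eta$ except finitely many, exactly one term has the largest
indicator. Hence $K(g)=K$. Let $U_\gamma$ be the unitary operator on
$\ell ^2(\Gamma )$ which corresponds to multiplying
$\sum c_{\gamma '}\pi (\gamma ')$ from the right by $\pi (\gamma )$. Then
\begin{equation}\label{Factor}
A_{g_\eta}=R_\eta ^*A_{f_\eta}R_\eta ,\qquad
R_\eta =\sum _{\gamma \in W}e^{\scal \gamma \eta}U_\gamma .
\end{equation}

Suppose that every $\eta$ is regular. Then every $R_\eta$ is bounded from below.
It is therefore invertible, because the $U_\gamma$ generate a finite von Neumann
algebra. Adding an imaginary vector to $\eta$ conjugates $R_\eta$ by a diagonal
unitary operator which fixes $\delta _0$. Hence
$$
\eta \mapsto (R_\eta ^{-1}\nabla R_\eta \, \delta _0,\delta _0)
$$
is entire on $\C ^2$ and independent of $\im \eta$, and thereby constant. But it
tends to $\gamma$ along any real ray on which the vertex $\gamma$ dominates. This
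is a contradiction, since $W$ has at least two points. Thus some $g^w$ does not
generate a frame. By \eqref{uDef} we have $K(g^w)=K$, and (1) fails.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%
\section{Consequences and further remarks}\label{sec5}
%%%%%%%%%%%%%%%%%%%%%%%

We end with some explicit forms of Theorem \ref{ThmDiagram}, comments on its
scope, and a table which summarizes the results.

\subsection{Windows which generate frames at all irrational densities}

If $P$ is a summand of $K$, then the boundary of $K$ contains a translate of each
edge of $P$. This gives the following.

\begin{cor}\label{CorEdge}
Let $g\in \mH _{\flat _1}(\R )\setminus 0$ and let $\Lambda$ have irrational
density $D>1$. Then $\mG (g,\Lambda )$ is a frame, unless the boundary of $K(g)$
contains a translate of a segment $[0,\gamma ]$ with
$\gamma \in \Gamma \setminus 0$.

In particular, every $g\in \mH _{0,\flat _1}(\R )\setminus 0$ generates a frame on
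every lattice of irrational density larger than one.
\end{cor}

The last assertion holds because $K(g)=\{ 0\}$ for such $g$. In terms of the
Hermite coefficients, it applies whenever $|c_n(g)|\lesssim r^n(n!)^{-1/2}$ for
every $r>0$. The same conclusion holds whenever $K(g)$ is strictly convex.

The segments in the boundary of a convex set have at most countably many
directions. For \emph{any} non-zero $g\in \mH _{\flat _1}(\R )$, the lattices of
density larger than one which do not give frames therefore lie in countably many
explicit hypersurfaces. On each of these, either the density is a fixed rational
number, or a fixed integer combination of the generators is parallel to an edge
of $K(g)$.

\subsection{Windows close to Hardy's bound}

Let $\widehat g(\xi )=(2\pi )^{-1/2}\int g(t)e^{-it\xi}\, dt$. The next result
only involves the sizes of $g$ and $\widehat g$.

\begin{cor}\label{CorHardy}
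Let $a,b\ge 0$ and let $\Lambda$ have irrational density $D>1$. Then the
following conditions are equivalent:
\begin{enumerate}
\item $\mG (g,\Lambda )$ is a frame for every $g\neq 0$ such that
$$
|g(t)|\lesssim e^{-\frac 12t^2+a|t|}\quad \text{and}\quad
|\widehat g(\xi )|\lesssim e^{-\frac 12\xi ^2+b|\xi |}\text ;
$$
\item the origin is the only point of $\Gamma$ in $[-2a,2a]\times [-2b,2b]$.
\end{enumerate}
\end{cor}

\begin{proof}
By \cite{NTV}, $g\in \mH _{\flat _1}(\R )$ if and only if $g$ satisfies such
bounds for some $a$ and $b$. The bounds in (1) give
$$
|G(\sqrt 2\eta _1)|\lesssim \int e^{-(t-\eta _1)^2+a|t|}\, dt
\lesssim e^{a|\eta _1|}.
$$
Since $\V \widehat g(z)=G(-iz)$, we also get
$|G(-i\sqrt 2\eta _2)|\lesssim e^{b|\eta _2|}$. Hence
$K(g)\subseteq [-a,a]\times [-b,b]$, and (2) implies (1) by Corollary
\ref{CorEdge}.

If $\gamma \in \Gamma \setminus 0$ violates (2), then
$g=(1+\pi (\gamma ))\pi (-\gamma /2)\phi$ satisfies the bounds in (1). As in
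\eqref{Factor}, $A_g$ has the right factor $1+U_\gamma$. This factor is not
bounded from below, since $U_\gamma$ is unitarily equivalent to a direct sum of
bilateral shifts. Hence $\mG (g,\Lambda )$ is not a frame.
\end{proof}

The window in the last paragraph shows that, for every lattice,
$\mH _{0,\flat _1}(\R )$ in Corollary \ref{CorEdge} cannot be replaced by
$\mH _{\flat _1}(\R )$.

\subsection{The scope of the results}

When $K(g)$ does have a $\Gamma$-polygon as a summand, the diagram alone need not
decide the frame property, and the answer can be intricate.

\begin{example}
Assume \eqref{Rect} with $\alpha$ irrational, and let
$$
g(t)=\phi (t-1)+\phi (t+1)+(2\cos (2\pi t/\alpha )-E)\phi (t),\qquad E\in \R .
$$
The diagram is the same for all $E$. As in \eqref{Factor} we have
$A_g=(H-E)A_\phi (H-E)$, where $H$ is Harper's operator with frequency
$1/\alpha$. Hence $\mG (g,\Lambda )$ is a frame if and only if $E$ lies outside
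the spectrum of $H$, which is a Cantor set \cite{AJ}.
\end{example}

\begin{rem}
The irrationality cannot be removed from Theorem \ref{ThmDiagram}. The first
Hermite function has the diagram $\{ 0\}$, but it does not generate frames on
rectangular lattices of density $(n+1)/n$, $n\ge 1$ (see \cite{LN}). We do not
treat the frame problem at rational densities, or in several variables.
\end{rem}

\begin{center}
\footnotesize
\begin{tabular}{l||l|l|l}
Space & $|\V g(z)|\lesssim$ & $\mG (g,\Lambda )$ & Reference\\[1ex]
\hline
& & &\\[-1.5ex]
$\Sigma _1$ & & frame iff $N$ is finite and & Thm. \ref{ThmCrit}\\
& & differentiable at $0$ &\\[1ex]
$\mH _{0,\frac 12}$ & $e^{r|z|^2}$, every $r$ & always complete, and the
& Thms. \ref{ThmTrop}, \ref{ThmCompl}\\
& & singular set is a tropical curve &\\[1ex]
$\mH _{\flat _1}$ & $e^{r|z|}$, some $r$ & frame unless a $\Gamma$-polygon
& Thm. \ref{ThmDiagram}\\
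& & is a summand of $K(g)$ &\\[1ex]
$\mH _{0,\flat _1}$ & $e^{r|z|}$, every $r$ & always a frame
& Cor. \ref{CorEdge}
\end{tabular}

\medskip

Table 1: Non-zero windows on lattices of irrational density $D>1$.
\end{center}

\end{document}
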